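\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemmas}{Lemma}[subsection]
\newtheorem{propositions}[lemmas]{Proposition}
\theoremstyle{definition}
\newtheorem{step}{Step}

\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\def\PP{\mathbb{P}}
\def\ZZ{\mathbb{Z}}

\title{Non-commutative graded domains of global dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Hilbert series of the connected graded domains which are generated in degree one and have subexponential growth and global dimension at most four. No noetherian, Gorenstein or finite presentation hypothesis is made. Up to dimension three these algebras are Artin--Schelter regular, and in dimension four exactly three series occur. The main tool is a non-commutative intersection theorem for modules of projective dimension two.
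\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the extent to which the global dimension of a graded domain determines its size.

The usual models for non-commutative projective spaces are the regular algebras of Artin and Schelter \cite{AS}. They are defined by three conditions: finite global dimension, finite Gelfand--Kirillov dimension and the Gorenstein property. The two dimensions are expected to agree. Without the Gorenstein condition one may still ask whether a connected graded algebra of global dimension $d$ and subexponential growth has a Hilbert series of the form
\[
\frac{1}{(1-t^{e_1})\cdots(1-t^{e_d})}.
\]
This question goes back to Anick, who proved that the answer is yes for monomial algebras \cite{Anick}. See \cite{Nak} for recent work involving series of this form.

In concrete situations one gets hold of a Hilbert series through geometry. The three-dimensional regular algebras are treated in \cite{ATV} by means of their point modules. Van den Bergh computes the ranks of the graded pieces of a non-commutative $\PP^1$-bundle by comparing line modules with point modules \cite{VdB}. For an abstract domain this approach meets two obstacles.
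\begin{itemize}
\item There need not be any point modules or line modules.
\item Those which exist need not be in general position with respect to the modules one wants to study.
\end{itemize}
We get around both by constructing \emph{approximate line modules}. These are second syzygies whose Hilbert series, after division by a large multiplicity, tend to $(1-t)^{-2}$. They exist over every graded domain whose Hilbert function is unbounded and subexponential, once the degrees have been divided by their greatest common divisor. They lead to a positive answer to Anick's question for domains generated in degree one, up to dimension four.

\begin{theorem}\label{main}
Let $A$ be a connected graded domain over an algebraically closed field. Assume that $A$ is generated in degree one and has subexponential growth and global dimension $d\le 4$.
\begin{enumerate}
\item If $d\le 3$ then $A$ is Artin--Schelter regular.
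\item If $d=4$ then $A$ is finitely presented and its Hilbert series is one of
\begin{equation}\label{three}
\frac1{(1-t)^4},\qquad \frac1{(1-t)^3(1-t^2)},\qquad \frac1{(1-t)^2(1-t^2)(1-t^3)}.
\end{equation}
In the first case $A$ is Koszul.
\end{enumerate}
In particular $\GK A=d$.
\end{theorem}

The proof rests on the following inequalities, in which the generators may have arbitrary degrees. We write $H_M$ for the Hilbert series of $M$.

\begin{theorem}\label{intersection}
Let $A$ be a connected graded domain over an algebraically closed field, with subexponential growth and unbounded Hilbert function.
\begin{enumerate}
\item Let $M$ be a left bounded, locally finite graded module with $\pd M\le e\le 2$. Then $H_M/((1-t)^eH_A)$ has non-negative coefficients. In particular, if $A$ and $M\ne0$ are finitely generated then
\[
\GK A\le \GK M+\pd M .
\]
\item If $A$ has global dimension $d\le4$ then $1/((1-t)^dH_A)$ has non-negative coefficients. In particular $\dim A_n\le\binom{n+d-1}{d-1}$ for all $n$.
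\end{enumerate}
\end{theorem}

Part (1) imposes no homological condition on $A$. For commutative rings the inequality between dimensions is the intersection theorem of Peskine and Szpiro \cite{PS}, which holds for all finite projective dimensions.

We have not been able to reach that generality. An approximate line module accounts for two homological degrees, and it can be used once on each side. This is why we stop at four. Anick's question for domains of higher dimension is not settled here, and we prove nothing about the noetherian property in dimension four.

\medskip

The closest earlier results are the following. Stephenson and Zhang showed that a noetherian connected graded algebra of global dimension three is regular \cite{SZ}. Lu, Palmieri, Wu and Zhang obtained the list \eqref{three} for regular domains, starting from the self-duality of the resolution of the trivial module, and all three series occur in that class \cite{LPWZ}. Self-duality is not available to us. Indeed Rogalski and Sierra have constructed noetherian domains of global dimension four with Hilbert series $(1-t)^{-4}$ which are not Gorenstein \cite{RS}. Thus Theorem \ref{main}(1) does not extend to $d=4$.

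Several of the ideas we use come from elsewhere. Constraining a resolution by pairing it with an object of known Hilbert function is the method of Eisenbud and Schreyer \cite{ES}. Our test modules imitate ideals of points in generic position \cite{GO}. Their construction is a linear version of the tiling arguments of amenability theory \cite{OW,Elek}, and its inductive step is a variant of a lemma of Amitsur \cite{Amitsur}. Lemma \ref{progression} is an easy case of the linear Vosper theorem \cite{BSZ}.

\section{Notations and conventions}

Throughout, $k$ is an algebraically closed field and $A=k\oplus A_1\oplus A_2\oplus\cdots$ is a graded domain with $a_i=\dim A_i<\infty$. We put $a_i=0$ for $i<0$. We assume that $A$ has \emph{subexponential growth}, that is, $H_A=\sum_i a_it^i$ converges for $|t|<1$.

Modules are graded, left bounded and locally finite, but not necessarily finitely generated. Such a module $M$ has a minimal free resolution by modules of the same kind. The number of generators of degree $j$ of its $i$-th term is denoted by $\beta_{ij}(M)$. For a left module this is $\dim\Tor_i(k,M)_j$. We put
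\[
p_M=H_M/H_A=\sum_{i,j}(-1)^i\beta_{ij}(M)t^j\in\ZZ((t)).
\]
The coefficient of $t^j$ in $f$ is written $[t^j]f$, and $f\succeq g$ means that $[t^j]f\ge[t^j]g$ for all $j$. For a real number $x$ we put $x_+=\max(x,0)$.

\section{Approximate line modules}

\subsection{Generalities}

Because of the growth condition, no two homogeneous elements of $A$ generate a free algebra. Hence $A$ is a graded Ore domain. We denote its graded division ring of fractions by $Q$ (see \cite{NVO}). Tensoring with $Q$ defines the rank of a module, which is additive on exact sequences.

If $X,Y$ are non-zero finite dimensional subspaces of $A$ then the kernel of $X\otimes Y\to XY$ contains no non-zero decomposable tensor. Comparing with the dimension of the Segre variety gives the familiar inequality
\begin{equation}\label{hopf}
\dim XY\ge\dim X+\dim Y-1.
\end{equation}

For the rest of this section we make the following assumption.
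\begin{itemize}
\item[(U)] The sequence $(a_i)_i$ is unbounded, and the integers $i$ with $A_i\ne0$ have greatest common divisor one.
\end{itemize}
These integers form a monoid. So we may fix $g\ge1$ such that $A_j\neq0$ for all $j\ge g$. Then
\begin{equation}\label{monotone}
a_{i+j}\ge a_i\qquad\text{for all $i\in\ZZ$ and $j\ge g$.}
\end{equation}
In particular $a_i$ tends to infinity.

\begin{lemmas}\label{window}
There is a sequence of integers $N\to\infty$ along which $a_{N+i}/a_N\to1$ for every fixed $i\in\ZZ$.
\end{lemmas}
\begin{proof}
Fix $T\ge0$ and $\epsilon>0$. If $a_{N+T+g}>(1+\epsilon)a_{N-T-g}$ held for all large $N$ then $A$ would grow exponentially. So the opposite inequality holds for arbitrarily large $N$. By \eqref{monotone} all $a_{N+i}$ with $|i|\le T$ lie between $a_{N-T-g}$ and $a_{N+T+g}$. Now let $T\to\infty$ and $\epsilon\to0$.
\end{proof}

\subsection{Generic maps}

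A set of $m$ general points on a commutative variety imposes $\min(m,\dim K)$ conditions on a linear system $K$. The next lemma is a substitute for this fact.

\begin{lemmas}\label{generic}
Let $P\neq 0$ be a finitely generated free left module and let $m$ be a positive integer. Let $\mathcal K$ be a finite set of subspaces, each contained in a graded piece of $P$. Then there is a sequence of maps $\phi:P^{\oplus\nu}\to A(N)$, with $\nu\to\infty$, which has the following properties.
\begin{enumerate}
\item $a_{N+i}/\nu\to m$ for every fixed $i$.
\item $\dim(\ker\phi\cap K^{\oplus\nu})/\nu\to(\dim K-m)_+$ for $K\in\mathcal K$.
\item $\ker\phi\cap K^{\oplus\nu}=0$ for those $K\in\mathcal K$ with $\dim K\le m$.
\end{enumerate}
\end{lemmas}
\begin{proof}
Let $N$ run through the large members of the sequence in Lemma \ref{window}. Write $P=\bigoplus_sA(-e_s)$ and put
\[
U=\Hom(P,A(N))=\bigoplus_sA_{N+e_s},\qquad \alpha=\min_sa_{N+e_s},\qquad \nu=\lfloor\alpha/m\rfloor-1 .
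\]
Then $\nu\to\infty$ and (1) holds. Since $A$ is a domain, evaluation at a non-zero $x\in P_i$ is a linear map $U\to A_{N+i}$ of rank at least $\alpha$.

Let $K\subset P_i$ be a member of $\mathcal K$ of dimension $\kappa>0$. Let $Y\subset A_{N+i}$ be a subspace with $\dim Y\le\alpha-\kappa$. For each non-zero $x\in K$, the $f\in U$ with $f(x)\in Y$ form a subspace of codimension at least $\kappa$. The lines in $K$ form a variety of dimension $\kappa-1$, so these subspaces do not cover $U$. Hence there is an $f\in U$ with $\dim(Y+f(K))=\dim Y+\kappa$.

Applying this repeatedly we find $\phi=(f_1,\ldots,f_\nu)\in U^\nu$ such that
\[
\min(\nu\kappa,\alpha-\kappa)\le\dim\phi(K^{\oplus\nu})\le\min(\nu\kappa,a_{N+i}).
\]
The first inequality is an open condition on $\phi$ and the second always holds. So a general $\phi$ satisfies both for all $K\in\mathcal K$ at once. Dividing by $\nu$ gives (2). If $\kappa\le m$ then $\nu\kappa\le\alpha-m\le\alpha-\kappa$, which gives (3).
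\end{proof}

\subsection{The construction}

Let $h$ be the Hilbert function of $P$. Up to the factor $\nu$, the kernel of $\phi$ has approximately the Hilbert function $(h_i-m)_+$. If $h$ is nearly linear around the degree where it crosses $m$, this is nearly the Hilbert function of a sum of line modules.

\begin{propositions}\label{lines}
Assume \textup{(U)}. There is a sequence of exact sequences of left modules
\begin{equation}\label{line}
0\to J\to F\to G\to C\to0,
\end{equation}
with $F,G$ finitely generated free and $J_i=0$ for $i<0$, and a corresponding sequence of numbers $\mu>0$, such that the following hold for every fixed $i\in\ZZ$.
\begin{enumerate}
\item $\dim J_i=(i+1)_+\,\mu+o(\mu)$.
\item $\dim C_i=(-i-1)_+\,\mu+o(\mu)$.
\item If $A$ is generated in degree one and $i\ge1$ then $\beta_{0i}(J)=o(\mu)$.
\end{enumerate}
\end{propositions}
\begin{proof}
Fix $T\ge1$ and $\epsilon>0$. It is enough to construct one sequence \eqref{line} for which the errors in the degrees $|i|\le T$ are $O(\epsilon\mu)$, with an implied constant depending only on $T$ and $a_1$.

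\begin{step}
We find a free module whose Hilbert function is nearly linear on a long interval.

Put $b_i=a_i+a_{i-1}+\cdots+a_{i-g+1}$. This sequence is unbounded, and it is non-decreasing by \eqref{monotone}. Therefore the series $B(x)=\sum_i(b_i-b_{i-1})x^i$, which converges for $0<x<1$, tends to infinity as $x\to1$. Choose an integer $w>2(2T+1)/\epsilon$ and put
\[
P=\bigoplus_{0\le u<g,\ 0\le v<w}A(-u-v),\qquad h_i=\dim P_i .
\]
Then $\delta_i:=h_i-h_{i-1}=b_i-b_{i-w}\ge0$, and we have
\begin{gather*}
\sum_n\delta_nx^n=(1+x+\cdots+x^{w-1})B(x),\\
|\delta_{n+1}-\delta_n|\le(b_{n+1}-b_n)+(b_{n+1-w}-b_{n-w}).
\end{gather*}
It follows that as $x\to1$
\[
\sum_n\Bigl(\epsilon\delta_n-\sum_{|i|\le T}|\delta_{n+i+1}-\delta_{n+i}|\Bigr)x^n\ \ge\ \bigl(\epsilon w-2(2T+1)+o(1)\bigr)B(x)\ \to\ \infty .
\]
So infinitely many coefficients on the left are positive. Take such a coefficient, with index $n\ge g+w$. Replace $P$ by $P(n)$ and renumber $h_i$ and $\delta_i$ accordingly. Now $P$ is generated in negative degrees, $\delta:=\delta_0$ is positive, and
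\[
|\delta_i-\delta|\le\epsilon\delta\qquad\text{for }|i|\le T.
\]
Put $m=h_{-1}>0$. Then $h_i\le m$ for $i<0$, and $h_i-m=(i+1)\delta+O(\epsilon\delta)$ for $|i|\le T$.
\end{step}

\begin{step}
We construct \eqref{line} and prove (1) and (2).

Apply Lemma \ref{generic} to $P$, $m$ and a set $\mathcal K$ which contains all $P_i$ with $i\le T$. If $A$ is generated in degree one we also include the spaces $K_{is}$ defined in the next step. Let $F\to G$ be the resulting map $\phi$ and put $\mu=\nu\delta$. Then $J_i=0$ for $i<0$, and for $i\le T$ we have
\[
\dim J_i/\nu\to(h_i-m)_+,\qquad \dim C_i/\nu\to(m-h_i)_+ .
\]
For large $\nu$ this gives (1) and (2) with errors $O(\epsilon\mu)$.
\end{step}

\begin{step}
We prove (3).

Let $x_1,\ldots,x_r$ be a basis of $A_1$ and let $0\le i<T$. Put
\[
E_s=x_1P_i+\cdots+x_sP_i,\qquad K_{is}=\{f\in P_i\mid x_sf\in E_{s-1}\}\quad(2\le s\le r).
\]
Then $E_r=P_{i+1}$ and $\dim E_1=h_i$. Multiplication by $x_s$ identifies $P_i/K_{is}$ with $E_s/E_{s-1}$. The dimension $\gamma$ of this space is therefore at most $\delta_{i+1}\le(1+\epsilon)\delta$.

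By Lemma \ref{generic}(2) the image of $J_i$ in $(P_i/K_{is})^{\oplus\nu}$ has dimension
\[
\nu\bigl((h_i-m)-(h_i-\gamma-m)_+\bigr)+o(\nu)=\nu\min(\gamma,h_i-m)+o(\nu).
\]
Since $h_i-m\ge\delta$, the image of $x_sJ_i$ in $(E_s/E_{s-1})^{\oplus\nu}$ has codimension at most $\epsilon\mu+o(\nu)$. Summing over $s$ we find that, for large $\nu$, the space $A_1J_i+x_1F_i$ has codimension $O(\epsilon\mu)$ in $F_{i+1}$.

Finally $J_{i+1}\cap x_1F_i=x_1J_i$, because $G$ is torsion free. Hence $J_{i+1}/A_1J_i$ embeds in $F_{i+1}/(A_1J_i+x_1F_i)$, and so $\beta_{0,i+1}(J)=O(\epsilon\mu)$.\qedhere
\end{step}
\end{proof}

\section{The intersection theorem}

In this section we prove Theorem \ref{intersection}. For a free module $F$ we let $F^{\le j}$ be the submodule generated by the elements of degree at most $j$. It is free of finite rank.

Suppose that the degrees occurring in $A$ have greatest common divisor $u$. Then every module is a direct sum of shifts of modules living in degrees divisible by $u$. Moreover $f/(1-t^u)^e\succeq0$ implies $f/(1-t)^e\succeq0$. So we may divide all degrees by $u$ and assume (U).

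\begin{proof}[Proof of Theorem \ref{intersection}(1)]
The case $e=0$ is trivial. If $e=1$, let $0\to F_1\to F_0$ be the minimal resolution of $M$. Since $F_1^{\le j}$ embeds in $F_0^{\le j}$ we have
\[
[t^j]\frac{p_M}{1-t}=\rk F_0^{\le j}-\rk F_1^{\le j}\ge0 .
\]

Let $e=2$. Passing to the opposite algebra if necessary, we may assume that $M$ is a right module. From \eqref{line} we get $\Tor_i(M,J)=\Tor_{i+2}(M,C)=0$ for $i\ge1$. Tensoring the minimal resolution of $M$ with $J$ therefore yields
\[
p_MH_J=H_{M\otimes_AJ}\succeq0 .
\]
Each coefficient on the left involves a fixed finite set of the numbers $\dim J_i$. So we may divide by $\mu$ and pass to the limit. By Proposition \ref{lines}(1) the result is $p_M/(1-t)^2\succeq0$.

If $M\ne0$ we conclude that $H_M/(1-t)^e\succeq t^vH_A$, where $v$ is the lowest degree of $M$. Division by $1-t$ raises the rate of polynomial growth by at most one. This gives the statement on Gelfand--Kirillov dimensions.
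\end{proof}

\begin{proof}[Proof of Theorem \ref{intersection}(2)]
If $d\le2$ we apply (1) to $M=k$. If $d=3$ or $4$ then $\pd J\le d-2\le 2$, since $J$ is a second syzygy. So (1) applies to $J$ itself and gives
\[
\frac{H_J}{(1-t)^{d-2}H_A}\succeq0 .
\]
Dividing by $\mu$ and passing to the limit we obtain $q:=1/((1-t)^dH_A)\succeq0$. As $q$ has constant term one, it follows that $(1-t)^{-d}=qH_A\succeq H_A$.
\end{proof}

\section{Domains generated in degree one}

From now on $A$ is generated by $V=A_1$. If $a_1\le1$ then $A$ is $k$ or $k[x]$, and Theorem \ref{main} is clear. So we assume $a_1\ge2$. By \eqref{hopf} we then have
\begin{equation}\label{increase}
a_{j+1}\ge a_j+1\qquad(j\ge0).
\end{equation}
In particular (U) holds. We define integers $c_j$ by
\[
c(t)=\sum_{j\ge0}c_jt^j=\frac1{(1-t)^3H_A}.
\]

\subsection{Ranks of syzygies}

In global dimension at most four, Theorem \ref{intersection} bounds the partial sums of the $c_j$ from below. We now bound the $c_j$ themselves from above.

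\begin{lemmas}\label{ranks}
Let $M$ be a left module with $\pd M\le2$ and $M_i=0$ for $i<0$. Then for $j\ge0$
\[
[t^j]\frac{p_M}{1-t}+\beta_{2,j+1}(M)\ \le\ \frac{\dim M_j}{a_j}+\sum_{i=1}^j\beta_{0i}(M).
\]
\end{lemmas}
\begin{proof}
Let $0\to F_2\to F_1\to F_0$ be the minimal resolution of $M$. By minimality it has a subcomplex
\[
0\to F_2^{\le j+1}\to F_1^{\le j}\to F_0^{\le j}.
\]
The left hand side of our inequality is the alternating sum of the ranks in this subcomplex. Let $\Omega$ be the image of the last map. Since $F_2^{\le j+1}$ lies in the kernel of that map, the alternating sum is at most
\[
\rk F_0^{\le j}-\rk\Omega=\sum_{i=0}^j\beta_{0i}(M)-\rk\Omega .
\]
By linear algebra over $Q$, the module $\Omega$ projects injectively to a sum of $\rk\Omega$ of the summands $A(-i)$ of $F_0^{\le j}$. These have $i\ge 0$, so $\dim\Omega_j\le a_j\rk\Omega$. On the other hand $\Omega_j$ is the kernel of $(F_0)_j\to M_j$, so $\dim\Omega_j\ge\beta_{00}(M)a_j-\dim M_j$. Thus $\rk\Omega\ge\beta_{00}(M)-\dim M_j/a_j$, which finishes the proof.
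\end{proof}

\begin{propositions}\label{upper}
Assume that $A$ has global dimension at most four, and let $J,\mu$ be as in Proposition \ref{lines}. Then for $j\ge0$
\begin{align}
\limsup\frac{\beta_{2,j+1}(J)}{\mu}&\le\frac{j+1}{a_j}-c_j,\label{beta2}\\
\limsup\frac{\beta_{1,j+1}(J)}{\mu}&\le\frac{j+1}{a_j}-c_{j+1}.\label{beta1}
\end{align}
In particular $c_j\le0$ whenever $a_j>j+1$.
\end{propositions}
\begin{proof}
We have $\pd J\le2$, and $p_J/\mu$ tends coefficientwise to $(1-t)c(t)$. So \eqref{beta2} follows from Lemma \ref{ranks} and Proposition \ref{lines}(1),(3). Taking the coefficient of $t^{j+1}$ in $p_J$ gives
\[
\beta_{2,j+1}(J)-\beta_{1,j+1}(J)=(c_{j+1}-c_j)\mu+o(\mu),
\]
which turns \eqref{beta2} into \eqref{beta1}. The last assertion holds because $c_j$ is an integer and the left hand side of \eqref{beta2} is non-negative.
\end{proof}

\subsection{Recognizing regular algebras of dimension three}

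We recall the criterion of Artin, Tate and Van den Bergh. Let $(r,s)$ be $(3,2)$ or $(2,3)$. Let $B$ be an algebra with generators $x=(x_1,\ldots,x_r)^t$ of degree one and an $r$-dimensional space $R$ of relations of degree $s$. It is \emph{standard} if there is an $r\times r$ matrix $\mathsf M$ of tensors of degree $s-1$ such that the entries of $\mathsf Mx$ and the entries of $x^t\mathsf M$ both form a basis of $R$. It is \emph{non-degenerate} if in addition $\mathsf M$ has rank at least $r-1$ at every point of $\PP^2$ (for $r=3$) or of $\PP^1\times\PP^1$ (for $r=2$).

By \cite[Theorem 1]{ATV} a non-degenerate standard algebra is regular of dimension three. Its Hilbert series is $(1-t)^{-3}$ if $r=3$ and $(1-t)^{-2}(1-t^2)^{-1}$ if $r=2$.

\begin{lemmas}\label{progression}
Let $y\in Q_0\setminus k$ and let $X\subset Q_i$ be a subspace with $\dim X=3$ and $\dim(X+yX)\le4$. Then $X$ has a basis of the form $z,yz,y^2z$.
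\end{lemmas}
\begin{proof}
The space $X'=X\cap y^{-1}X$ has dimension at least two and $X'+yX'\subset X$. So there is a non-zero $z\in X'\cap y^{-1}X'$. The elements $z,yz,y^2z$ lie in $X$. They are independent since $y$ is transcendental over $k$.
\end{proof}

\begin{propositions}\label{dimthree}
Assume that one of the following holds.
\begin{enumerate}
\item $a_1=3$, $a_2=6$ and $a_3\ge10$.
\item $a_1=2$, $a_2=4$, $a_3=6$ and $a_4\ge9$.
\end{enumerate}
Then $A$ is a quotient of a three-dimensional regular algebra with $a_1$ generators of degree one.
\end{propositions}
\begin{proof}
Put $r=a_1$ and $s=5-r$. Let $R\subset V^{\otimes s}$ be the space of relations of $A$ of degree $s$. It has dimension $r$. Put $B=TV/(R)$ and $W=(R\otimes V)\cap(V\otimes R)$. Since
\[
a_{s+1}\le\dim B_{s+1}=r^{s+1}-2r^2+\dim W,
\]
there is a non-zero $\omega\in W$. Write $\omega=x^t\mathsf Mx$. The entries of $\mathsf Mx$ and of $x^t\mathsf M$ lie in $R$. We show that $B$ is standard and non-degenerate. Below $k[y]_{\le e}$ stands for the span of $1,y,\ldots,y^e$.

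\medskip

(1) We claim that for every two-dimensional subspace $X\subset V$
\begin{equation}\label{claim}
\dim R\cap(X\otimes V)\le1 .
\end{equation}
Suppose this fails, so that $\dim XV\le4$. Let $v,v'$ be a basis of $X$ and put $y=v^{-1}v'$. Then $\dim(V+yV)\le4$, and Lemma \ref{progression} gives
\[
V=k[y]_{\le2}\,z=z\,k[u]_{\le2}\qquad\text{where } u=z^{-1}yz .
\]
As $v,v'\in V$, the element $y$ is a rational function of $u$ of degree $e=1$ or $2$. We have $A_2=z\,k[u]_{\le2}\,k[y]_{\le2}\,z$. After clearing denominators, $k[u]_{\le2}\,k[y]_{\le2}$ becomes the space of all binary forms of degree $2+2e$. So $a_2$ is $5$ or $7$. This contradiction proves \eqref{claim}.

If the entries of $\mathsf Mx$ are dependent then $\omega\in X\otimes V\otimes V$ for some two-dimensional $X$. By \eqref{claim} we get $\omega=f\otimes v$ with $v\in V$. But then $\omega\in V\otimes R$ shows that $R$ contains a non-zero decomposable tensor, which is impossible in a domain. The same argument for the opposite algebra applies to $x^t\mathsf M$. Thus $B$ is standard.

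If $\mathsf M$ has rank at most one at a point of $\PP^2$ then two independent relations lie in $X\otimes V$, where $X$ consists of the linear forms vanishing at that point. This contradicts \eqref{claim}.

\medskip

(2) If the entries of $\mathsf Mx$ are dependent then $\omega=v\otimes f$ with $v\in V$. Hence $R$ contains a non-zero tensor $v\otimes f'$. This is impossible since $A$ is a domain and $A_2=V\otimes V$. Together with the symmetric argument this shows that $B$ is standard.

Suppose that $\mathsf M$ vanishes at a point of $\PP^1\times\PP^1$. The forms vanishing at this point make up a three-dimensional space $X\subset A_2$, which contains $yV$ for some non-zero $y\in V$. Since $R\subset X\otimes V$ we have $\dim XV=4$. Let $v,v'$ be a basis of $V$ and put $u=v'v^{-1}$. Then $\dim(X+Xu)=4$, so $X=z\,k[u]_{\le2}$ by the opposite version of Lemma \ref{progression}.

Let $\sigma$ be the automorphism $f\mapsto v^{-1}fv$ of $Q_0$. Because $yv,yv'\in X$, the element $\sigma(u)=(yv)^{-1}(yv')$ is a rational function of $u$ of degree $e=1$ or $2$. Furthermore
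\[
A_2=v\,k[\sigma u]_{\le1}\,k[u]_{\le1}\,v,\qquad
A_3=v^2\,k[\sigma^2u]_{\le1}\,k[\sigma u]_{\le1}\,k[u]_{\le1}\,v .
\]
If $e=1$ this gives $a_2=3$. If $e=2$ then $k(\sigma^2u)\subset k(\sigma u)\subset k(u)$ are quadratic extensions with bases $1,\sigma u$ and $1,u$, and so $a_3=8$. Both contradict our hypotheses.
\end{proof}

\subsection{The Hilbert series}

\begin{propositions}\label{series}
Assume that $A$ has global dimension $d\le4$. Then either $A$ is regular of dimension at most three, or $d=4$ and $H_A$ is one of the series \eqref{three}.
\end{propositions}
\begin{proof}
If $H_A$ is in the list \eqref{three} then $d=4$ by Theorem \ref{intersection}(2). In every case that theorem gives $c(t)/(1-t)\succeq0$, that is,
\begin{equation}\label{partial}
c_0+\cdots+c_j\ge0\qquad\text{for all }j.
\end{equation}
We have $c_0=1$. By \eqref{increase} there are three cases to consider.

Assume first that $a_1\ge3$. Then $a_j>j+1$ for $j\ge1$, so $c_j\le0$ for $j\ge1$ by Proposition \ref{upper}. In view of \eqref{partial}, either $c=1$ or $c=1-t^b$ for some $b\ge1$. The values $b=1,2$ give the first two series in \eqref{three}. Otherwise Proposition \ref{dimthree}(1) applies, and $A$ is a quotient of a regular algebra $B$ with $H_B=(1-t)^{-3}$. Since $H_A=H_B/c\succeq H_B$ we get $A=B$.

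Assume next that $a_1=2$ and $a_2=3$. The quadratic relation of $A$ is a tensor of rank two. It defines a regular algebra of dimension two with Hilbert series $(1-t)^{-2}$. By \eqref{increase} this algebra is equal to its quotient $A$.

Assume finally that $a_1=2$ and $a_2=4$. Then $c_1=1$ and $c_2=0$, and Proposition \ref{upper} gives $c_j\le0$ for $j\ge2$. By \eqref{partial}, $c$ is a polynomial whose negative coefficients add up to at least $-2$.

Since $H_A$ converges in the open unit disc, $c$ has no zeros there. As $c(0)=1$ and the leading coefficient is an integer, the product of the zeros has absolute value at most one. Hence all zeros lie on the unit circle, and therefore $t^{\deg c}c(t^{-1})=\pm c(t)$. This leaves only
\[
c=1+t\qquad\text{and}\qquad c=(1+t)(1-t^b),\quad b\ge3 .
\]
The value $b=3$ gives the third series in \eqref{three}. Otherwise Proposition \ref{dimthree}(2) applies, and comparing Hilbert series as before shows that $A$ is regular of dimension three.
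\end{proof}

\subsection{The degrees of the relations}

In this last section we assume that $d=4$. Thus $1/H_A$ is a polynomial of degree $l=4$, $5$ or $7$. In all three cases
\begin{equation}\label{tail}
c_j=0\quad\text{for }j>l-3,\qquad a_j>j+1\quad\text{for }j\ge l-3 .
\end{equation}

\begin{propositions}\label{relations}
We have $\Tor_i(k,k)_e=0$ for $i\ge2$ and $e>l-4+i$.
\end{propositions}
\begin{proof}
We use descending induction on $i$, the case $i\ge5$ being trivial. Let $2\le i\le4$ and $e\ge l-3+i$.

Consider the cokernel $C$ in \eqref{line}, and let $S\subset C_{-2}$ be the subspace annihilated by $V$. It is a submodule, isomorphic to a sum of copies of $k$ placed in degree $-2$. Its codimension in $C_{-2}$ is at most $a_1\dim C_{-1}$. By Proposition \ref{lines}(2) we therefore have
\[
\dim S=\mu+o(\mu),\qquad\dim(C/S)_j=o(\mu)\quad\text{for each }j\ge-2 .
\]
There is an exact sequence
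\[
\Tor_{i+1}(k,C/S)_{e-2}\to\Tor_i(k,k)_e\otimes S\to\Tor_i(k,C)_{e-2}.
\]
The first term is a subquotient of $\bigoplus_u\Tor_{i+1}(k,k)_u\otimes(C/S)_{e-2-u}$. By induction only $0\le u\le l-3+i\le e$ contribute, so this term has dimension $o(\mu)$. By \eqref{line} the last term embeds in $\Tor_{i-2}(k,J)_{e-2}$. We conclude that
\[
\dim\Tor_i(k,k)_e\le\limsup\frac{\beta_{i-2,e-2}(J)}{\mu}.
\]

It remains to see that the right hand side is less than one. For $i=4$ this follows from \eqref{beta2} and \eqref{tail} with $j=e-3>l-3$. For $i=3$ it follows from \eqref{beta1} and \eqref{tail} with $j=e-3\ge l-3$. For $i=2$ it follows from Proposition \ref{lines}(3), since $e-2\ge l-3\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{series} gives (1) and the list of Hilbert series in (2). The equality $\GK A=d$ can be read off from the Hilbert series in each case. If $d=4$ then Proposition \ref{relations} shows that $A$ is defined by relations of degree at most $l-2$, so it is finitely presented. If $l=4$ it shows that $\Tor_i(k,k)$ is concentrated in degree $i$ for every $i$, so $A$ is Koszul.
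\end{proof}

\end{document}
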